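\documentclass[12pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[parfill]{parskip}
\usepackage{enumitem}
\setlist[enumerate,1]{label={(\roman*)}}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Small classes have bounded merge-width\\ and implicit representations}
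\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call a hereditary graph class \emph{small} if it has at most $n!\,2^{O(n)}$ labelled $n$-vertex members. Sylvester, Zamaraev and Zhukovskii recently showed that small classes have linear neighbourhood complexity. We prove that they have \emph{bounded merge-width}, a strictly stronger property, and that their first-order transductions are again small. We also prove that linear neighbourhood complexity suffices for adjacency labels of $O(\log n)$ bits. This improves on $O(\log^2 n)$ and settles the Small Implicit Graph Conjecture. Along the way we confirm a conjecture of Bonamy and Geniet: a class has bounded merge-width exactly when all its transductions have linear neighbourhood complexity. In particular, bounded merge-width and bounded flip-width coincide.
\end{abstract}

\section{Introduction}

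Can a bound on the number of graphs in a class force each of them to have a good decomposition? For a graph class $\cC$, write $\cC_n$ for the set of its members on the vertex set $[n]:=\{1,\dots,n\}$. Graphs are finite and simple, classes are closed under isomorphism, and logarithms are binary.

\paragraph{Small classes.}
We call $\cC$ \emph{small} if it is closed under induced subgraphs and $|\cC_n|\le n!c^n$ for some constant $c$ and all $n$. Excluding a minor makes a hereditary class small~\cite{NSTW06}, and so does bounding its twin-width~\cite{BGK22}. Twin-width was once conjectured to account for all small classes, but it does not~\cite{BGTT22,BDSZZ24}. Any general decomposition theorem for small classes must therefore use a more permissive notion.

\paragraph{Neighbourhood complexity.}
A class $\cC$ has \emph{linear neighbourhood complexity} if there is a constant $c$ such that
\[
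 |\{N_G(v)\cap A: v\in V(G)\}|\le c|A|
\]
for all $G\in\cC$ and all non-empty $A\subseteq V(G)$. For small classes, Bonnet, Duron, Sylvester and Zamaraev~\cite{BDSZ25} obtained this bound up to a logarithmic factor. Sylvester, Zamaraev and Zhukovskii removed that factor.

\begin{theorem}[{\cite[Theorem 1]{SZZ26}}]\label{thm:szz}
If a graph class is small, then its neighbourhood complexity is linear.
\end{theorem}

\paragraph{Merge-width.}
Dreier and Toru\'nczyk~\cite{DT25} introduced merge-width as a common generalisation of bounded twin-width and bounded expansion; we define it in Section~\ref{sec:mwdef}. Bounded merge-width implies linear neighbourhood complexity~\cite{BG25}. The converse fails, for instance for complete graphs with each edge subdivided twice. Small classes are monadically dependent~\cite{DMT24}, so a recent theorem of Dreier, M\"ahlmann, Pilipczuk and Toru\'nczyk~\cite{DMPT26} bounds the merge-width of their $n$-vertex members by $n^{o(1)}$ at every fixed radius.

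\paragraph{Main result.}
We replace this bound by a constant, which strengthens Theorem~\ref{thm:szz}.

\begin{theorem}\label{thm:main}
Every small graph class has bounded merge-width.
\end{theorem}

The converse is false, since subcubic graphs have bounded merge-width and do not form a small class. Our proof uses Theorem~\ref{thm:szz}, applied to several auxiliary classes. It also uses the following characterisation, whose last condition is defined in Section~\ref{sec:depth}.

\begin{theorem}\label{thm:char}
For a graph class $\cC$, the following are equivalent:
\begin{enumerate}[nosep]
\item $\cC$ has bounded merge-width;
\item $\cC$ has bounded flip-width;
\item every first-order transduction of $\cC$ has linear neighbourhood complexity;
\item $\cC$ has linear depth-$q$ complexity for every $q\ge0$.
\end{enumerate}
\end{theorem}

The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) were known. The equivalence of (i) and (ii) is the first half of \cite[Conjecture~1.17]{DT25}, and that of (i) and (iii) was conjectured by Bonamy and Geniet~\cite{BG25}.

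\paragraph{Implicit representations.}
An \emph{adjacency labelling scheme} assigns binary strings to the vertices of each graph in a class, so that one fixed decoder can tell from two strings whether their vertices are adjacent. It is an \emph{implicit representation} if the strings have length $O(\log n)$ on $n$-vertex graphs. Hereditary classes with $2^{O(n\log n)}$ graphs need not have one~\cite{HH22}. The \emph{Small Implicit Graph Conjecture}~\cite{BDSZZ24b} predicts that small classes always do. It was known for weakly sparse small classes~\cite{BDSZ25}, and the best general bound was $O(\log^2 n)$~\cite{BDSZ25,SZZ26}. We prove the conjecture in a more general form.

\begin{theorem}\label{thm:labels}
Every class of linear neighbourhood complexity admits an implicit representation. In particular, every small class admits one.
\end{theorem}

The order $\log n$ is optimal, and the constant must depend on the class, even among small classes~\cite{BDSZZ24}.

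\paragraph{Transductions.}
Our last result says that smallness survives every first-order definable operation.

\begin{theorem}\label{thm:trans}
Every first-order transduction of a small class is small.
\end{theorem}

\subsection{Applications and discussion}

\paragraph{Powers and distance-$r$ neighbourhoods.}
Let $\cC^{(r)}$ consist of the induced subgraphs of $r$-th powers of graphs in $\cC$. The open problem stated in~\cite{SZZ26} asks whether $\cC^{(r)}$ is small whenever $\cC$ is. Since $\cC^{(r)}$ is a transduction of $\cC$, Theorems~\ref{thm:trans} and~\ref{thm:szz} answer it, together with the related question on distance-$r$ neighbourhoods.

\begin{corollary}
Let $\cC$ be small and $r\ge1$. Then $\cC^{(r)}$ is small, and in every graph of $\cC$ the balls of radius $r$ have $O(|A|)$ distinct intersections with any non-empty set $A$.
\end{corollary}

\paragraph{Colourings and homogeneous pairs.}
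Bonamy and Geniet~\cite{BG25} proved the next two properties for classes of bounded merge-width. Theorem~\ref{thm:main} transfers them to small classes.

\begin{corollary}
Every small class is $\chi$-bounded and has the strong Erd\H{o}s--Hajnal property.
\end{corollary}

\paragraph{Labels for bounded merge-width.}
Theorem~\ref{thm:labels} covers all classes of bounded merge-width, which confirms another conjecture from~\cite{DT25}. Drabik et al.~\cite{DDG26} proposed to approach it through \emph{short} merge sequences, in which each step merges boundedly many parts into one. We bypass this requirement and do not decide whether such sequences always exist.

\paragraph{Unlabelled graphs.}
Our counting arguments control only labelled or rigid structures. They leave the following known question open (see~\cite{BNOST24}).

\begin{problem}
Does every small class have only $2^{O(n)}$ non-isomorphic $n$-vertex graphs?
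\end{problem}

\subsection{Proof strategy of the main results}

\paragraph{A hierarchy of nets.}
We construct sets $S_0\subseteq S_1\subseteq\dots\subseteq S_\ell=V(G)$ with $\ell=O(\log n)$ and $|S_0|=O(1)$. Each $S_j$ defines a partition $\cP_j$ of $V(G)$. The key property is that every neighbourhood agrees with the neighbourhood of some vertex of $S_j$ outside a bounded number of parts of $\cP_{j+1}$. Thus $S_j$ is a net for a distance defined by $S_{j+1}$.

This requirement is circular: a vertex added to $S_j$ also enters $S_{j+1}$ and changes the distance. However, distances can only grow, so vertices that were once far apart stay far apart. We may therefore choose all the nets simultaneously, as one maximal family. Haussler's packing lemma then bounds $|S_j|$ by $O(|S_{j-1}|)$ plus a small fraction of $|S_{j+1}|$, which forces $|S_0|=O(1)$.

Packing arguments have long been used to obtain low crossing numbers~\cite{Wel88,CW89}. For linear neighbourhood complexity they give crossing number $O(\log n)$ (see~\cite{CMY26}). Chains of partitions defined by nested vertex sets appear in~\cite{DDG26}. The closest construction to ours is that of~\cite{DMPT26}, which builds such a chain in $O(\log n)$ successive steps, each adding to the width. Choosing the levels together avoids this accumulation. The greedy enlargement is also related to the closure lemma for sparse graphs~\cite{DDF16}.

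\paragraph{From nets to merge-width.}
To control paths of length $r$, we let $\cP_j$ be the result of $r+1$ rounds of a variant of colour refinement. Smallness guarantees that it still has $O(|S_j|)$ parts. After flipping according to a majority rule, each step along a path costs one round of refinement and a constant factor in the number of parts reached.

\paragraph{From nets to labels.}
The partitions $\cP_j$ form a tree, and each neighbourhood is described by a subtree with boundedly many nodes on each level. The decoder descends the tree, as in the schemes of~\cite{BGK22,DDG26}. In our setting a node may have many children, so a single pointer may cost $\log n$ bits. We use a Shannon-type code in which a pointer is cheap when many vertices share it. The costs for each vertex then telescope to $O(\log n)$.

\section{Preliminaries}

When the graph $G$ is fixed, $V$ denotes its vertex set and $N(v)$ the open neighbourhood of $v$. We put $E(u,v)=1$ if $u\in N(v)$ and $E(u,v)=0$ otherwise; in particular $E(v,v)=0$. The \emph{trace} of a set $X$ on a set $U$ is $X\cap U$. For a partition $\cP$ of $V$, we write $\cP(v)$ for the part containing $v$. A \emph{transversal} of $\cP$ consists of one vertex from each part.

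\subsection{Packing lemma}

We need Haussler's packing lemma~\cite{Hau95} in the following form. It follows from \cite[Lemma~23]{BDSZ25}, because the hypothesis bounds the VC-dimension in terms of $c$.

\begin{theorem}[Packing lemma]\label{thm:packing}
For every $c\ge1$ there is $\kappa\ge1$ with the following property. Let $\cH$ be a family of subsets of a finite set $T$ with at most $c|U|$ traces on every non-empty $U\subseteq T$. If $K\ge1$ is an integer and any two members of $\cH$ differ in more than $K$ elements, then $|\cH|\le1+\kappa|T|/K$.
\end{theorem}

\subsection{Partitions of bounded depth}\label{sec:depth}

The \emph{signature} of a vertex $v$ on a partition $\cP$ is the function $P\mapsto\{E(v,x):x\in P\}$ on its parts. We say that $v$ \emph{crosses} a set $P$ if $E(v,\cdot)$ takes both values on $P$.

Let $S\subseteq V$. In the partition $\cP^0(S)$, the vertices of $S$ are singletons and the other vertices are grouped by their neighbourhoods in $S$. Two vertices share a part of $\cP^{q+1}(S)$ if they share a part of $\cP^q(S)$ and have the same signature on $\cP^q(S)$. A signature on a partition determines the signature on every coarser partition. Hence induction on $q$ gives the following.

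\begin{observation}\label{obs:mono}
If $S\subseteq S'$ and $q\le q'$, then $\cP^{q'}(S')$ refines $\cP^q(S)$. Each vertex of $S$ is a singleton part of $\cP^q(S)$ and crosses no part of it.
\end{observation}

A graph is \emph{$(q,c)$-linear} if $|\cP^q(S)|\le c|S|$ for all non-empty $S\subseteq V$. A class has \emph{linear depth-$q$ complexity} if all its graphs are $(q,c)$-linear for one constant $c$. For $q=0$ this is the same as linear neighbourhood complexity.

\subsection{Merge-width and transductions}\label{sec:mwdef}

A \emph{chain} is a sequence of partitions $\cQ_0,\dots,\cQ_m$ of $V$ that runs from $\{V\}$ to the partition into singletons, each refining the one before. A \emph{merge sequence} is a chain together with sets $R_0\supseteq\dots\supseteq R_m$ of vertex pairs, such that between any two (possibly equal) parts of $\cQ_j$, the pairs outside $R_j$ are all edges or all non-edges. Its \emph{radius-$r$ width} is the largest number of parts of $\cQ_{j+1}$ met by a ball of radius $r$ in the graph $(V,R_j)$, over all $j<m$. A class has \emph{bounded merge-width} if, for each $r$, its graphs have merge sequences of radius-$r$ width bounded by a constant.

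Given a partition $\cQ$ and a symmetric function $\delta:\cQ\times\cQ\to\{0,1\}$, join distinct $u,v\in V$ whenever $E(u,v)\ne\delta(\cQ(u),\cQ(v))$. The resulting graph is a \emph{$\cQ$-flip} of $G$. We use the equivalence of merge-width and transient merge-width, due to Drabik, Dumas, Geniet, Nowakowski, Pilipczuk and Toru\'nczyk.

\begin{theorem}[{\cite[Theorem 1.1]{DDG26}}]\label{thm:transient}
A class $\cC$ has bounded merge-width if and only if for every $r$ there is $w$ such that each $G\in\cC$ has a chain $\cQ_0,\dots,\cQ_m$ and, for each $j<m$, a $\cQ_j$-flip in which every ball of radius $r$ meets at most $w$ parts of $\cQ_{j+1}$.
\end{theorem}

Repeated partitions are harmless here, since one can keep only the last of each run.

Fix a first-order formula $\varphi(x,y)$ in the language of graphs with finitely many unary predicates, called \emph{colours}. Take $G\in\cC$, colour it arbitrarily, join distinct $u,v$ whenever $\varphi(u,v)\vee\varphi(v,u)$ holds, and pass to an induced subgraph. All graphs obtained in this way form the \emph{transduction} $\varphi(\cC)$.

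We do not need the definition of flip-width~\cite{Tor23}, only three facts about it. Bounded merge-width implies bounded flip-width~\cite{DT25}. Transductions preserve bounded flip-width~\cite{Tor23}. Bounded flip-width implies linear neighbourhood complexity~\cite{BG25}.

\section{A hierarchy of nets}\label{sec:hier}

All our results rest on the following theorem.

\begin{theorem}\label{thm:hier}
For every $c\ge1$ there is an integer $K$ with the following property. Let $G$ be a $(q,c)$-linear graph on $n$ vertices, let $A\subseteq V$ be non-empty, and put $\ell:=\lceil\log n\rceil+1$. Then there are sets $A\subseteq S_0\subseteq S_1\subseteq\cdots$, with $S_j=V$ for $j\ge\ell$, and transversals $T_j$ of the partitions $\cP_j:=\cP^q(S_j)$, such that:
\begin{itemize}[nosep]
\item[(H1)] $|\cP_1|\le K|A|$;
\item[(H2)] $T_j\subseteq S_{j+1}$ for all $j\ge0$;
\item[(H3)] for all $j\ge0$ and $v\in V$, there is $s\in S_j$ such that $N(v)\sd N(s)$ meets at most $K$ parts of $\cP_{j+1}$.
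\end{itemize}
\end{theorem}

\begin{proof}
Take $\kappa$ from Theorem~\ref{thm:packing}, and set $b:=4c$ and $K:=\lceil16\kappa c^2\rceil$. Fix a linear order on $V$. Any tuple $(X_0,\dots,X_{\ell-1})$ of vertex sets defines, recursively,
\[
 S_0:=A\cup X_0,\qquad S_j:=T_{j-1}\cup X_j\ \ (0<j<\ell),\qquad S_j:=V\ \ (j\ge\ell),
\]
where $T_j$ is the set of least elements of the parts of $\cP_j:=\cP^q(S_j)$. We have $S_j\subseteq T_j\subseteq S_{j+1}$, which gives (H2). The least element of a part remains least when the part is split. So, by Observation~\ref{obs:mono} and induction on $j$, enlarging any $X_i$ can only enlarge the sets $S_j,T_j$ and refine the partitions $\cP_j$.

Call the tuple \emph{separated} if, for all $j<\ell$ and all distinct $x,y\in X_j$, the set $N(x)\sd N(y)$ meets more than $K$ parts of $\cP_{j+1}$. The tuple of empty sets is separated. Choose a separated tuple that is maximal under coordinatewise inclusion.

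Suppose that (H3) fails for $j$ and $v$. Then $v\notin S_j$, so $j<\ell$ and $v\notin X_j$. Add $v$ to $X_j$. Before the addition, $N(v)\sd N(x)$ met more than $K$ parts of $\cP_{j+1}$ for each $x\in X_j$. The addition only refines the partitions, so the new tuple is separated. This contradicts maximality and proves (H3).

It remains to prove (H1). Let $x,y\in X_j$ be distinct. Both lie in $S_{j+1}$, so $N(x)\sd N(y)$ is a union of parts of $\cP_{j+1}$. It therefore contains more than $K$ vertices of $T_{j+1}$. Neighbourhoods have at most $|\cP^q(U)|\le c|U|$ traces on any non-empty set $U$, so Theorem~\ref{thm:packing} yields
\[
 |X_j|\le1+\frac{\kappa|T_{j+1}|}{K}\le 1+\frac{\kappa c|S_{j+1}|}{K}\le1+\frac{|S_{j+1}|}{4b}.
\]
Put $m:=\max_{0\le j\le\ell}|S_j|/b^j$. For $0<j<\ell$ we have $|S_j|\le c|S_{j-1}|+|X_j|$, and hence $|S_j|/b^j\le m/4+1+m/4$. Also $|S_0|\le|A|+1+m/4$ and $|S_\ell|/b^\ell\le1$. Thus $m\le m/2+|A|+1$, and so $m\le4|A|$. Finally, $|\cP_1|\le c|S_1|\le cbm\le16c^2|A|\le K|A|$.
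\end{proof}

We call this data a \emph{hierarchy of depth $q$ over $A$}. Given one, put $\cA_j:=\cP^0(S_j)$. Each part of $\cA_j$ meets $T_{j+1}$, since $\cP_{j+1}$ refines $\cA_j$. We round neighbourhoods to unions of parts of $\cA_j$ by majority vote:
\[
 M_j(v):=\bigcup\bigl\{P\in\cA_j:\ |N(v)\cap P\cap T_{j+1}|>\tfrac12|P\cap T_{j+1}|\bigr\}.
\]

\begin{lemma}\label{lem:maj}
For all $j\ge0$ and $v\in V$:
\begin{itemize}[nosep]
\item[(M1)] $v$ crosses at most $K$ parts of $\cA_j$, and $M_j(v)$ agrees with $N(v)$ on the other parts;
\item[(M2)] $M_j(v)$ depends only on the part $\cA_{j+2}(v)$;
\item[(M3)] $N(v)\sd M_j(v)$ meets at most $2K$ parts of $\cP_{j+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $s$ from (H3). It crosses no part of $\cA_j$ or $\cP_{j+1}$, so every such part crossed by $v$ meets $N(v)\sd N(s)$. Hence $v$ crosses at most $K$ parts of each of these partitions, and (M1) follows. Property (M2) holds because $T_{j+1}\subseteq S_{j+2}$.

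Among all unions of parts of $\cA_j$, the set $M_j(v)$ has the fewest disagreements with $N(v)$ on $T_{j+1}$. Comparing it with $N(s)$, we see that $N(v)\sd M_j(v)$ contains at most $K$ vertices of $T_{j+1}$. A part of $\cP_{j+1}$ that meets $N(v)\sd M_j(v)$ is either contained in this set or crossed by $v$. There are at most $K$ parts of each kind.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Theorem~\ref{thm:main} follows at once from Theorem~\ref{thm:char} and the next statement.

\begin{theorem}\label{thm:depth}
A small graph class has linear depth-$q$ complexity for every $q\ge0$.
\end{theorem}

We prove Theorem~\ref{thm:depth} in Section~\ref{sec:small} and Theorem~\ref{thm:char} in Section~\ref{sec:char}.

\subsection{Proof of Theorem~\ref{thm:depth}}\label{sec:small}

A \emph{structure} is a finite set with a fixed finite list of unary and binary relations. Small classes of structures are defined exactly as for graphs.

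\paragraph{Rigid codes.}
Fix a small class $\cC$ of structures and an integer $k$. An \emph{$n$-code} is a triple $(G,\chi,f)$, where $G\in\cC$ has at most $kn$ elements, $\chi:V(G)\to[k]$, and $f:[n]\to V(G)\times[k]$. The first coordinates of the values of $f$ are the \emph{named} elements. Isomorphisms of codes must respect $\chi$ and $f$. A code is \emph{rigid} if the identity is its only automorphism. This is automatic when all elements are named.

\begin{lemma}\label{lem:code}
There are at most $n!\,2^{O(n)}$ rigid $n$-codes up to isomorphism. Consequently, a hereditary class is small if, for every $n$, each of its members on $[n]$ can be reconstructed by a fixed rule from the isomorphism type of a rigid $n$-code.
\end{lemma}

\begin{proof}
Let $c\ge1$ witness the smallness of $\cC$. At most $N!c^Nk^N(kN)^n$ codes have ground set $[N]$, and a rigid code on $N$ elements has exactly $N!$ isomorphic copies among them. So the number of types is at most $\sum_{N\le kn}(ck)^N(kN)^n\le n!\,2^{O(n)}$.
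\end{proof}

\paragraph{Arrays.}
An \emph{array of length $r$} consists of disjoint, possibly empty, layers $X_0,\dots,X_r$, with an \emph{entry} $e(x,y)$ from a fixed finite alphabet $\Sigma$ for each $x\in X_i$ and $y\in X_{i-1}$. We view it as a structure with one relation for each layer and each symbol.

Let $r\ge1$. Two elements of $X_1$ are \emph{equivalent} if they have the same entries with $X_0$. The \emph{contraction} of the array has length $r-1$. Its first layer is the set of equivalence classes of $X_1$, and its further layers are $X_2,\dots,X_r$. The entry between $z\in X_2$ and a class $P$ is the set $\{e(z,x):x\in P\}$. All other entries are unchanged.

\begin{lemma}\label{lem:contract}
Let $\cX$ be a small class of arrays of length $r\ge1$. In every member of $\cX$, the layer $X_1$ has $O(1+|X_0|)$ equivalence classes. Moreover, the contractions of members of $\cX$ form a small class.
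\end{lemma}

\begin{proof}
If $r=1$, put $X_2:=\emptyset$. To each array associate the bipartite graph with parts $X_1$ and $(X_0\cup X_2)\times\Sigma$, in which $x$ is adjacent to $(y,\sigma)$ when the entry between $x$ and $y$ is $\sigma$. An $n$-vertex induced subgraph can be reconstructed from the sub-array on the elements it involves, with $f$ recording the element and symbol of each vertex. All elements of this code are named, so these induced subgraphs form a small graph class by Lemma~\ref{lem:code}. Theorem~\ref{thm:szz} now shows that, for every $Y\subseteq X_0\cup X_2$,
\begin{equation}\label{eq:rows}
 \text{the elements of $X_1$ have $O(1+|Y|)$ distinct vectors of entries with $Y$.}
\end{equation}
Taking $Y=X_0$ proves the first assertion.

The contractions form a hereditary class, since deleting an equivalence class amounts to deleting all its members. Consider a contraction with $n$ elements, identified with $[n]$, and an array in $\cX$ that produces it. Choose an inclusion-minimal set $X_0'\subseteq X_0$ whose entries distinguish all the equivalence classes. By minimality, no two elements of $X_0'$ have the same entries with $X_1$. Also $|X_0'|\le n$: if its elements are added one at a time, each must separate two classes that were not yet separated.

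Let $X_1'\subseteq X_1$ contain exactly one element for each vector of entries with $X_0'\cup X_2$. By~\eqref{eq:rows}, $|X_1'|=O(n)$. The sub-array with layers $X_0',X_1',X_2,\dots,X_r$ has $O(n)$ elements and the same contraction. Make it a code by naming one member of each class and all elements of $X_2,\dots,X_r$, according to their labels in $[n]$. This code determines the labelled contraction.

An automorphism of the code fixes a member of each class, so it fixes $X_0'$ pointwise. It also fixes $X_2$ pointwise, and therefore $X_1'$. Thus the code is rigid, and Lemma~\ref{lem:code} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
Let $\cC$ be small, let $G\in\cC$, and let $S\subseteq V$ be non-empty. Form an array of length $q+1$ in which $X_0$ is a copy of $S$ and every other layer is a copy of $V$. The entry between copies of $u$ and $v$ records $E(u,v)$ and whether $u=v$. A sub-array can be reconstructed from the subgraph of $G$ induced by the vertices it involves, all of them named. So the sub-arrays of all these arrays form a small class.

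Contract the array $q+1$ times. After $i+1$ contractions, its first layer is a partition $\cR_i$ of $V$. Repeated use of Lemma~\ref{lem:contract} gives $|\cR_i|=O(|S|)$, with a constant depending only on $\cC$ and $q$. We have $\cR_0=\cP^0(S)$. The entries of a vertex with the parts of $\cR_i$ determine both its own part and its signature on $\cR_i$. By induction, $\cR_i$ refines $\cP^i(S)$ for every $i\le q$. Hence $|\cP^q(S)|=O(|S|)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:char}}\label{sec:char}

Let $r\ge1$ and $q:=r+1$. Let $G$ be $(q,c)$-linear, and fix a hierarchy of depth $q$ over a set $A$.

\paragraph{The partitions.}
Two vertices share a part of $\cQ_j$ if they share a part of $\cA_j$ and the functions $M_0,\dots,M_j$ take the same values on them. Then $\cQ_{j+1}$ refines $\cQ_j$, and $\cQ_\ell$ consists of singletons.

\begin{lemma}\label{lem:few}
Each part of $\cP^1(S_j)$ meets at most $4^K$ parts of $\cQ_j$.
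\end{lemma}

\begin{proof}
Such a part $Z$ lies inside one part of $\cA_j$. By (M2), $M_i$ is constant on $Z$ for $i\le j-2$. For $i\in\{j-1,j\}$ with $i\ge0$, all vertices of $Z$ have the same signature on $\cA_i$. By (M1), their sets $M_i(\cdot)$ can differ only on the at most $K$ parts that they cross. So $M_i$ takes at most $2^K$ values on $Z$.
\end{proof}

\paragraph{The flips.}
The next lemma is the step from single edges to paths.

\begin{lemma}\label{lem:flip}
There is $w=w(K,r)$ such that for every $j\ge0$ some $\cQ_j$-flip $F_j$ has the following property. For each $Z\in\cP_{j+1}$, the vertices within distance $r$ of $Z$ in $F_j$ lie in at most $w$ parts of $\cQ_{j+1}$.
\end{lemma}

\begin{proof}
Let $Y$ be a transversal of the common refinement $\cP^*$ of $\cP_{j+1}$ and $\cQ_j$. For $P\in\cQ_j$, let $M_P$ be the common value of $M_j$ on $P$. Put $k:=2K4^K$. By (M3) and Lemma~\ref{lem:few},
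\begin{equation}\label{eq:dev}
 |(N(u)\sd M_P)\cap Y|\le k\qquad\text{for all }u\in P.
\end{equation}
For $P,Q\in\cQ_j$, set $\delta(P,Q):=1$ if $E(u,y)=1$ for more than half of the pairs $(u,y)\in(P\cap Y)\times(Q\cap Y)$, and $\delta(P,Q):=0$ otherwise. This function is symmetric. Let $F_j$ be the flip it defines.

Let $D_P$ be the union of the parts $Q$ with $\delta(P,Q)=1$, and put $W_P:=D_P\sd M_P$. This is a union of parts of $\cQ_j$. If $Q\subseteq W_P$, then at least half of the pairs $(u,y)$ above satisfy $E(u,y)=\delta(P,Q)$, and for these pairs $y\in N(u)\sd M_P$. Summing over $Q$ and using~\eqref{eq:dev}, we get
\[
 \tfrac12|P\cap Y|\,|W_P\cap Y|\le k|P\cap Y|.
\]
As $P\cap Y\neq\emptyset$, the set $W_P$ is a union of at most $2k$ parts of $\cP^*$. For $u\in P$ we have
\begin{equation}\label{eq:nbr}
 N_{F_j}(u)\subseteq N(u)\sd D_P\subseteq(N(u)\sd M_P)\cup W_P.
\end{equation}

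Now let $1\le i\le r$ and $Z\in\cP^{i+1}(S_{j+1})$. By Lemma~\ref{lem:few}, $Z$ meets at most $4^K$ parts $P$ of $\cQ_j$. Fix one of them. The vertices $u\in Z\cap P$ have the same signature on $\cP^i(S_{j+1})$, and $M_P$ is a union of parts of this partition. Hence all the sets $N(u)\sd M_P$ meet the \emph{same} parts of $\cP^i(S_{j+1})$. By (M3) there are at most $2K$ such parts. It follows from~\eqref{eq:nbr} that $Z$ and its neighbours in $F_j$ lie in at most
\[
 h:=1+4^K(2K+2k)
\]
parts of $\cP^i(S_{j+1})$.

Apply this for $i=r,r-1,\dots,1$, starting from a part of $\cP_{j+1}=\cP^{r+1}(S_{j+1})$. The vertices within distance $r$ of that part lie in at most $h^r$ parts of $\cP^1(S_{j+1})$. By Lemma~\ref{lem:few}, we can take $w:=4^Kh^r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
The facts recalled in Section~\ref{sec:mwdef} give (i)$\Rightarrow$(ii)$\Rightarrow$(iii).

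For (iv)$\Rightarrow$(i), fix $r\ge1$ and $G\in\cC$, and run the construction above with $|A|=1$. Consider the chain $\{V\},\cQ_0,\dots,\cQ_\ell$. By (H1) and Lemma~\ref{lem:few}, $|\cQ_0|\le4^KK$, so any flip will do for its first step. Lemma~\ref{lem:flip} handles the other steps, and Theorem~\ref{thm:transient} gives (i).

For (iii)$\Rightarrow$(iv), use induction on $q$. The case $q=0$ is immediate. Let $G\in\cC$ and $\emptyset\neq S\subseteq V$, and treat $S$ as a colour. By the definition of $\cP^q(S)$, lying in the same part of it is expressed by a first-order formula that depends only on $q$.

Let $Y$ contain all vertices of the parts of $\cP^q(S)$ of size at most two, with colour $0$. Let it also contain three vertices of each larger part, with colours $1,2,3$. Join $v\notin Y$ to $y\in Y$, where $y$ lies in the part $P$, in the following cases:
\begin{itemize}[nosep]
\item $y$ has colour $0$ and $E(v,y)=1$;
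\item $y$ has colour $1$ and $v\in P$;
\item $y$ has colour $2$ and $P\cap N(v)\ne\emptyset$;
\item $y$ has colour $3$ and $P\setminus N(v)\ne\emptyset$.
\end{itemize}
The resulting graph belongs to a fixed transduction of $\cC$. In it, the neighbourhood of $v\notin Y$ determines the part of $v$ in $\cP^{q+1}(S)$. By (iii) and the induction hypothesis, $|\cP^{q+1}(S)|=O(|Y|)=O(|\cP^q(S)|)=O(|S|)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:labels}}

The statement about small classes follows from the general one by Theorem~\ref{thm:szz}. So let $G$ be a $(0,c)$-linear graph on $n\ge2$ vertices. Fix a hierarchy of depth $0$ over a single vertex. Here $\cP_j=\cA_j$, and $|\cP_0|\le K$ by (H1). Put $\cP_{-1}:=\{V\}$, $M_{-1}(v):=\emptyset$ and $k:=3K$.

\subsection{Marked nodes}

For $-1\le j\le\ell$, the parts of $\cP_j$ are the \emph{nodes of level $j$}. Equal sets on different levels count as different nodes. Under inclusion, the nodes form a tree with root $V$ and singleton leaves.

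For a node $P$ of level $j$, let $\beta(v,P):=1$ if $P\subseteq M_j(v)$, and $\beta(v,P):=0$ otherwise. If $v$ does not cross $P$, then $\beta(v,P)$ is the constant value of $E(v,\cdot)$ on $P$. This follows from (M1) for $j\ge0$, and from $E(v,v)=0$ for the root.

Every vertex \emph{marks} the root. A vertex $v$ marks a node $P$ with parent $P^-$ if $v$ crosses $P$ or $\beta(v,P)\ne\beta(v,P^-)$.

\begin{lemma}\label{lem:mark}
Let $v\in V$.
\begin{enumerate}[nosep]
\item The nodes marked by $v$ are closed under taking parents, and at most $k$ of them lie on each level.
\item For $u\in V$, if $P$ is the deepest node that contains $u$ and is marked by $v$, then $E(v,u)=\beta(v,P)$.
\item If $v$ marks a node $P$ of level $j$ but no child of $P$, then every vertex of $\cP_{j+2}(v)$ marks $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $v$ does not cross $P^-$, then it does not cross $P$, and $\beta(v,P)=\beta(v,P^-)$. So the parent of a marked node is crossed, and hence marked. Levels $-1$ and $0$ have at most $K$ nodes each. On a level $j\ge1$, at most $K$ nodes are crossed. Any other marked node there lies inside $N(v)\sd M_{j-1}(v)$, and (M3) allows at most $2K$ of these.

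(ii) If $P$ has level $\ell$, it is a singleton and is not crossed. Otherwise its child $Q\ni u$ is unmarked, so $E(v,u)=\beta(v,Q)=\beta(v,P)$.

(iii) This is clear for the root. For any other node, (ii) shows that $v$ does not cross $P$, so $\beta(v,P)\ne\beta(v,P^-)$. By (M2), both bits are unchanged if $v$ is replaced by another vertex of $\cP_{j+2}(v)$.
\end{proof}

\subsection{The labels}

\paragraph{Contexts.}
A \emph{context of level $j$} is an ordered pair $\gamma=(P,Q)$ of nodes, where $P$ has level $j$ and $Q$ has level $j$ or $j+1$. If the two levels are equal, the children of $\gamma$ are obtained by replacing $Q$ with one of its children. Otherwise they are obtained by replacing $P$ with one of its children. The contexts form a tree with root $(V,V)$, and each level occupies at most two generations of this tree. The \emph{rows} and \emph{columns} of $\gamma$ are
\[
 R(\gamma):=\{v\in P: v\text{ marks }Q\},\qquad C(\gamma):=\{u\in Q:u\text{ marks }P\}.
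\]
By Lemma~\ref{lem:mark}(i), a row of a context is also a row of its parent, and each vertex is a row of at most $k$ contexts in each generation. The same holds for columns.

\paragraph{Names.}
Give each child $\gamma'$ of $\gamma$ the weight
\[
 \frac{|R(\gamma')|}{|R(\gamma)|}+\frac{|C(\gamma')|}{|C(\gamma)|},
\]
reading $0/0$ as $0$. The weights of the children of $\gamma$ sum to at most $2k$. List these children by non-increasing weight, and let the \emph{name} of $\gamma'$ be its position in the list. The $i$-th child has weight at most $2k/i$. Thus
\begin{equation}\label{eq:name}
 \operatorname{name}(\gamma')\le2k\,\frac{|R(\gamma)|}{|R(\gamma')|}
 \qquad\text{and}\qquad
 \operatorname{name}(\gamma')\le2k\,\frac{|C(\gamma)|}{|C(\gamma')|},
\end{equation}
whenever the respective denominator is non-zero.

\paragraph{Encoder.}
The label of $v$ consists of two rooted trees. Its \emph{row tree} is formed by the contexts $\gamma=(P,Q)$ with $v\in R(\gamma)$, each annotated with the bit $\beta(v,Q)$. Its \emph{column tree} is formed by the contexts with $v\in C(\gamma)$, each annotated with $\beta(v,P)$. The label records only the shapes of the two trees, the bits, and the names of their non-root contexts.

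\paragraph{Decoder.}
Given the labels of $v$ and $u$, take the row tree of $v$ and the column tree of $u$. Start at their roots, and keep moving to a child whose name occurs in both trees. Siblings have distinct names, so the decoder is always at the same context in both trees. A common context $(P,Q)$ satisfies $v\in P$ and $u\in Q$, so there is never more than one possible move. Suppose the descent stops at $(P,Q)$. The parity of the number of moves tells the decoder which of two cases holds.

Suppose first that $P$ and $Q$ have the same level. If $Q$ has a child $Q'\ni u$, then $u$ is a column of $(P,Q')$. So $v$ is not a row of it, that is, $v$ does not mark $Q'$. By Lemma~\ref{lem:mark}(ii), $E(v,u)=\beta(v,Q)$, and the decoder reads this bit from the row tree.

Suppose now that the levels differ, and let $P'\ni v$ be a child of $P$. Then $v$ is a row of $(P',Q)$, so $u$ does not mark $P'$. Hence $E(u,v)=\beta(u,P)$, and the decoder reads this bit from the column tree.

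\subsection{The length of the labels}

Each tree has $O(k\ell)$ contexts, so its shape and bits take $O(k\ell)$ bits. A name $i$ has a self-delimiting encoding of length at most $2\log i+1$. By~\eqref{eq:name}, the names in the row tree of $v$ take $O(k\ell\log k)+2L$ bits, where
\[
 L:=\sum_{\gamma\to\gamma'}\log\frac{|R(\gamma)|}{|R(\gamma')|}
\]
and the sum runs over the edges of that tree. We show that $L\le6k\log n$.

If $\gamma$ is a context of level $j$ in the row tree, then $R(\gamma)\subseteq\cP_j(v)$. Suppose that $\gamma=(P,Q)$ is a leaf of this tree. Then $Q$ has level $j$, since otherwise $v$ would be a row of the child $(\cP_{j+1}(v),Q)$. So $v$ marks no child of $Q$, and Lemma~\ref{lem:mark}(iii) gives $R(\gamma)\supseteq\cP_{j+2}(v)$.

Split the edges of the row tree into downward paths, each ending at a leaf. Put
\[
 x_i:=\log\frac{|\cP_i(v)|}{|\cP_{i+1}(v)|}\ge0,\qquad\text{so that}\qquad\sum_{i\ge-1}x_i=\log n.
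\]
Along a path from level $a$ to a leaf of level $a'$, the terms of $L$ telescope to at most
\[
 \log\frac{|\cP_a(v)|}{|\cP_{a'+2}(v)|}=\sum_{i=a}^{a'+1}x_i.
\]
If $x_i$ appears in this sum, then the path has an edge whose lower end has level $i-1$, $i$ or $i+1$. The tree has at most $6k$ such edges, and the paths are edge-disjoint. So each $x_i$ appears for at most $6k$ paths, and $L\le6k\log n$.

Now consider the column tree of $v$. A context $\gamma$ of level $j$ in it satisfies $C(\gamma)\subseteq\cP_j(v)$. If $\gamma=(P,Q)$ is a leaf, then either $j=\ell$ or $Q$ has level $j+1$. In both cases $v$ marks no child of $P$, so $C(\gamma)\supseteq\cP_{j+2}(v)$. The same calculation therefore applies with $C$ in place of $R$.

Altogether, each label has $O(k\log k\cdot\log n)$ bits, where $k$ depends only on $c$. This proves Theorem~\ref{thm:labels}.\qed

\section{Proof of Theorem~\ref{thm:trans}}

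We first bound the number of first-order types over a set, as was done for sparse classes in~\cite{PST18}. We then use representatives of these types to build a rigid code.

\subsection{Counting types}

We use Gaifman's locality theorem~\cite{Gai82} with constants that do not depend on the number of colours. Since this uniformity matters, we recall the standard argument (see~\cite[Section~2.5]{EF95}).

For tuples $\bar a,\bar b$ of equal length in a coloured graph $F$, let $B_d(\bar a)$ be the set of vertices within distance $d$ of $\bar a$. Write $\bar a\approx_{d,p}\bar b$ if $(F[B_d(\bar a)],\bar a)$ and $(F[B_d(\bar b)],\bar b)$ satisfy the same formulas of quantifier rank at most $p$.

\begin{lemma}\label{lem:gaifman}
For all $t\ge0$ and $m\ge1$ there are $d$ and $p$ such that, in every graph $F$ with any finite number of colours, $m$-tuples with $\bar a\approx_{d,p}\bar b$ satisfy the same formulas of quantifier rank at most $t$.
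\end{lemma}

\begin{proof}
We use induction on $t$, the case $t=0$ being trivial. Let $d',p'$ work for $t-1$ and $m+1$, and write $\approx$ for $\approx_{d',p'}$. Each $\approx$-class is defined by a formula whose rank is bounded in terms of $d'$ and $p'$ alone. Put $d:=7d'+3$, and take $p$ large enough to express the statements transferred below. Let $\bar a\approx_{d,p}\bar b$, so that also $\bar a\approx\bar b$. By symmetry, it suffices to find, for each vertex $x$, a vertex $y$ with $\bar ax\approx\bar by$.

If $x\in B_{2d'+1}(\bar a)$, then the existence of $y$ transfers directly from $\bar a$ to $\bar b$. Otherwise it suffices to find $y\approx x$ outside $B_{2d'+1}(\bar b)$, because disjoint unions preserve equivalence up to rank $p'$. Suppose that $X:=\{y:y\approx x\}$ is contained in $B_{2d'+1}(\bar b)$. Take a largest subset of $X$ with pairwise distances greater than $4d'+2$. It has at most $m$ elements. By transfer, $X\cap B_{2d'+1}(\bar a)$ contains such a set of the same size. By maximality, $x$ is within distance $4d'+2$ of that set. So $x\in B_{6d'+3}(\bar a)\setminus B_{2d'+1}(\bar a)$. Transferring back gives a vertex of $X$ outside $B_{2d'+1}(\bar b)$, a contradiction.
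\end{proof}

The \emph{rank-$t$ type} of a vertex $v$ over a set $A$ is the set of formulas $\psi(x)$ of quantifier rank at most $t$, with any number of parameters from $A$, that $v$ satisfies.

\begin{lemma}\label{lem:types}
Let $\cC$ be small, and fix $t$ and a finite set of colours. In every coloured graph $G\in\cC$, there are $O(|A|)$ rank-$t$ types over any non-empty set $A\subseteq V$.
\end{lemma}

\begin{proof}
Take $d\ge1$ and $p$ from Lemma~\ref{lem:gaifman} with $m=1$. By Theorem~\ref{thm:depth}, we can apply Lemma~\ref{lem:flip} with $r=d$ to a hierarchy over $A$. Give the flip $F_0$ the colours of $G$ and one new colour for each part of $\cQ_0$.

Adjacency in $G$ is defined by a quantifier-free formula in this coloured graph. So are the conditions $x=a$ and $E(x,a)=1$ for $a\in A$, because $\cQ_0$ refines $\cP^0(A)$. Hence every formula about $G$ with parameters from $A$ translates into a parameter-free formula about $F_0$ of no larger rank. By Lemma~\ref{lem:gaifman}, vertices that are $\approx_{d,p}$-equivalent in $F_0$ have the same rank-$t$ type over $A$ in $G$.

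Fix $Z\in\cP_1$. By Lemma~\ref{lem:flip}, at most $w$ new colours occur within distance $d$ of $Z$ in $F_0$. With a bounded number of colours, there are boundedly many inequivalent formulas of rank at most $p$ in one free variable. So $Z$ meets boundedly many $\approx_{d,p}$-classes. Finally, $|\cP_1|\le K|A|$ by (H1).
\end{proof}

\subsection{A rigid code for a transduced graph}

Let $\cC$ be small and let $\varphi(x,y)$ have quantifier rank $t$. The class $\varphi(\cC)$ is hereditary. Consider a member $H$ of it on $[n]$. It arises from a coloured graph $G\in\cC$, with $[n]$ identified with a set $A_0\subseteq V$.

For $0\le i<t$, let $A_{i+1}$ contain exactly one vertex of each rank-$(t-i-1)$ type over $A_i$. Each vertex of $A_i$ is alone in its type, so $A_i\subseteq A_{i+1}$. By Lemma~\ref{lem:types}, $|A_t|=O(n)$. Our code is the graph $G[A_t]\in\cC$. The map $\chi$ records the colours of $G$ and membership in the sets $A_i$, and $f$ names the vertices of $A_0$ by their labels.

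For a formula $\psi$ of rank at most $t-i$, obtain $\psi^{(i)}$ by restricting every quantifier at nesting depth $j\ge1$ to the set $A_{i+j}$. For all tuples $\bar a$ from $A_i$,
\begin{equation}\label{eq:kernel}
 G\models\psi(\bar a)\quad\Longleftrightarrow\quad G[A_t]\models\psi^{(i)}(\bar a).
\end{equation}
This follows by induction on $\psi$. Indeed, if $\psi=\exists z\,\theta$, then any witness in $G$ can be replaced by the vertex of $A_{i+1}$ with the same rank-$(t-i-1)$ type over $A_i$. Taking $i=0$ and $\psi=\varphi$, we see that the code determines $H$.

It remains to check rigidity. An automorphism $\sigma$ of the code fixes $A_0$ pointwise and preserves every $A_i$ setwise. Suppose that it fixes $A_i$ pointwise, and let $x\in A_{i+1}$. By~\eqref{eq:kernel} with $i+1$ in place of $i$, the vertices $x$ and $\sigma(x)$ have the same rank-$(t-i-1)$ type over $A_i$ in $G$. Both lie in $A_{i+1}$, so they are equal. By induction, $\sigma$ is the identity. Lemma~\ref{lem:code} now shows that $\varphi(\cC)$ is small.\qed

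The same proof applies to transductions that first make a bounded number of copies of each vertex: the second coordinate of $f$ records which copy is meant.

\end{document}
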